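\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\title[The Zurek--Paz law]{The Zurek--Paz law for entropy production \\ in open quantum systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the von Neumann entropy of a coherent state evolving by a frictionless Lindblad equation with diffusion constant $D$. Zurek and Paz conjectured that it grows at a rate which is independent of $D$ and equals the sum of the positive Lyapunov exponents of the classical flow. We prove this law, to leading order on the time scale $\log(1/h)$ and for typical initial points, for smooth nonlinear Hamiltonians in any dimension and for $D=h^{2\beta}$, $0<\beta<1$. The law fails for $\beta>1$. It holds past the Ehrenfest time, and for one degree of freedom we find the whole entropy curve up to saturation. Earlier rigorous results of this kind concern linear dynamics.
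\end{abstract}

\maketitle

\section{Introduction}

When friction is neglected, the basic model for a quantum system monitored by its environment is the Lindblad equation
\begin{equation}\label{eq:lindblad}
\partial_t\rho=-\frac ih[P(t),\rho]-\frac{D}{2h^2}\sum_j[Z_j,[Z_j,\rho]].
\end{equation}
Here $\rho$ is a density matrix on $L^2(\R^n)$, $P$ is the Hamiltonian, the self-adjoint jump operators $Z_j$ are the monitored observables, and $D$ is the diffusion constant. The von Neumann entropy $S(\rho)=-\tr\rho\log\rho$ is constant when $D=0$ and nondecreasing when $D>0$. Zurek--Paz \cite{ZP94,ZP95} conjectured that, after a transient and before saturation, it grows at the sum of the positive Lyapunov exponents of the classical flow, whatever the value of $D$. They computed this for the inverted harmonic oscillator and argued that it should persist for nonlinear systems when $D\gg h^2$, see \cite[(12)]{ZP94}.

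The conjecture is supported by numerical work of Monteoliva--Paz \cite{MP00} and Bianucci--Paz--Saraceno \cite{BPS02}. The rigorous results we know of concern linear dynamics. Bianchi--Hackl--Yokomizo \cite{BHY18} and De Palma--Hackl \cite{DH22} proved the analogous law for the entanglement entropy of quadratic Hamiltonians, and Benatti et al.\ \cite{BCDFV03} treated dynamical entropies of quantized cat maps. For nonlinear Hamiltonians, Hern\'andez--Ranard--Riedel \cite{HRR23}, Galkowski--Zworski \cite{GZ24}, Li \cite{Li24} and Smith \cite{Sm26} compare \eqref{eq:lindblad} with a Fokker--Planck equation for long times. These comparisons do not address entropy. They also need at least $D\gg h^{4/3}$, a threshold which cannot be lowered in general \cite{HRR25}.

We prove the law for nonlinear Hamiltonians and for every power of $h$ in the range $h^2\ll D\ll1$ proposed by Zurek and Paz. Our starting point is the idea of Li \cite{Li24} that one unit of time makes the state smooth at scale $\sqrt D$, with constants independent of $D$, and that this can be combined with Duhamel's formula and contraction in trace norm. In \cite{Li24} the smoothing is proved for the Fokker--Planck equation. We prove it for the Lindblad equation itself, where it remains valid below the threshold $h^{4/3}$.

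\subsection{Assumptions on the evolution}
Write $z=(x,\xi)\in\R^{2n}$ and $\hat z=(x,-ih\partial_x)$. We take $P(t)$ to be the Weyl quantization of a real function $p(t,z)$ which is $1$-periodic in $t$, has $z$-derivatives of all orders continuous in $(t,z)$, and satisfies
\begin{equation}\label{eq:p}
|\partial_z^\alpha p(t,z)|\le C_\alpha,\qquad|\alpha|\ge2.
\end{equation}
Autonomous Hamiltonians are included. We treat both couplings considered in \cite{ZP94}:
\begin{enumerate}
\item[(a)] the $Z_j$ are the $2n$ components of $\hat z$;
\item[(b)] $p=\frac12|\xi|^2+V(t,x)$ and $Z_j=x_j$, $1\le j\le n$.
\end{enumerate}
Let $\varphi^t$ be the classical flow from time $0$, and let $\Omega\subset\R^{2n}$ be a bounded Borel set with $\varphi^1(\Omega)=\Omega$. By Oseledets' theorem, almost every $z\in\Omega$ has Lyapunov exponents $\pm\lambda_i(z)$ with $\lambda_1\ge\dots\ge\lambda_n\ge0$. We put
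\[
\Lambda=\lambda_1+\dots+\lambda_n,\qquad D=\eps^2,\qquad\eps=h^\beta,\qquad L=\log(1/h).
\]
No hyperbolicity or ergodicity is assumed.

\subsection{Entropy of an evolved coherent state}
Let $\rho_z(t)$ solve \eqref{eq:lindblad} with initial datum the standard coherent state centered at $z$, and let $S_z(t)=S(\rho_z(t))$. Define
\[
\tau_*(z)=\frac{\beta+\min(\beta,\frac12)}{\lambda_1(z)}\in(0,\infty].
\]
The following statement is a consequence of Theorem~\ref{thm:general}, which gives the entropy itself in every dimension.

\begin{theorem}\label{thm:ZP}
Assume \eqref{eq:p} and either {\rm(a)} or {\rm(b)}. The following limits hold as $h\to0$.
\begin{enumerate}
\item[(i)] Let $0<\beta<1$ and $0<\tau_1<\tau_2$. Then
\[
\frac{S_z(\tau_2L)-S_z(\tau_1L)}{\tau_2L-\tau_1L}\longrightarrow\Lambda(z)
\]
in $L^1$ on the set of $z\in\Omega$ such that $\tau_2<\tau_*(z)$ and every positive exponent satisfies $\lambda_i(z)\tau_1\ge\beta-\frac12$.
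\item[(ii)] Let $0<\beta<1$ and $n=1$. For every $\tau>0$, in $L^1(\Omega)$,
\[
\frac{S_z(\tau L)}{L}\longrightarrow
\begin{cases}
\min\{1,\ \lambda_1(z)\tau+1-2\beta\},&\beta\le\frac12,\\
\min\{1,\ (\lambda_1(z)\tau+\frac12-\beta)_+\},&\beta\ge\frac12.
\end{cases}
\]
\item[(iii)] Let $\beta>1$. For every $\tau>0$, $S_z(\tau L)/L\to0$ in $L^1(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{Remarks}
1. The state reaches macroscopic size at time $\min(\beta,\frac12)L/\lambda_1$, after which no Gaussian approximation is available. The law holds for twice as long when $\beta\le\frac12$, and for almost three times as long when $\beta$ is close to $1$. The endpoint $\tau_*$ cannot be improved in general, see \S\ref{sec:example}.

\noindent 2. By (i) and (iii), the threshold for the law is $D\sim h^2$ on the scale of powers of $h$. This does not conflict with \cite{HRR25}, where the Hamiltonian is tuned to $h$ and to one initial point.

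\noindent 3. For autonomous $p$, one can take for $\Omega$ any bounded sublevel set. Katok's diffeomorphism of the disc \cite{Ka79}, written as the time-one map of a compactly supported Hamiltonian, is an example with $n=1$ and $\lambda_1>0$ almost everywhere on $\Omega$.

\noindent 4. Our errors are $o(L)$, so the rate in (i) is an average over an interval of logarithmic length. We do not treat friction, the endpoint $\beta=1$, or individual initial points.

\noindent 5. The smoothing estimate of \S\ref{sec:smoothing} lets us insert phase space measurements which hardly change the final state. We then show that the entropy of the state is at least that of the measurement record. The link between decoherence and the entropy of repeated measurements appears in Alicki et al.\ \cite{ALPZ04}. Our bound on the probability of a record is related to the hyperbolic dispersion estimate of Anantharaman--Nonnenmacher \cite{AN07}, and our counting of orbits follows the pattern of Ruelle's inequality \cite{Ru78}.
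\end{Remarks}

\section{Coherent states and commutators}

We write $\Op(a)$ for the semiclassical Weyl quantization and use its standard calculus \cite[Chapter 4]{Zw12}. Put $H_a=(\partial_\xi a,-\partial_xa)$, let $B_r$ be the ball of radius $r$ about $0$, and let $|E|$ denote Lebesgue measure. Let $W_v$ be the unitary translations, $W_v\Op(a)W_v^*=\Op(a(\cdot-v))$. Let $\psi_w=W_w\psi_0$ with $\psi_0=(\pi h)^{-n/4}e^{-|x|^2/2h}$, let $\Pi_w$ be the projector on $\psi_w$, and let $d\mu=(2\pi h)^{-n}dw$. The Husimi measure of a vector and the anti-Wick quantization of a bounded function are
\[
dm_u(w)=|\langle\psi_w,u\rangle|^2d\mu(w),\qquad\cT(a)=\int a(w)\Pi_w\,d\mu(w).
\]
We recall the elementary facts
\begin{gather}
\int W_yAW_y^*\,d\mu(y)=(\tr A)I\quad\text{for $A$ of trace class},\label{eq:schur}\\
\|\cT(a)u\|^2\le\int|a|^2dm_u,\qquad\int|w-y|^2dm_u(w)=\|(\hat z-y)u\|^2+nh\|u\|^2,\label{eq:husimi}\\
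\int\langle\psi_w,A\psi_w\rangle\Pi_w\,d\mu(w)=\E\,W_gAW_g^*\quad\text{for bounded $A$},\label{eq:berezin}
\end{gather}
where $g$ is a centered Gaussian vector with covariance $hI$.

Define $\nabla A=-\partial_v(W_vAW_v^*)|_{v=0}$. Then $\nabla\Op(a)=\Op(\partial a)$, and $\frac ih[\Op(\ell),A]=H_\ell\cdot\nabla A$ for linear $\ell$. In both operator and trace norm, $\|W_vAW_v^*-A\|\le C|v|\,\|\nabla A\|$.

We need a one-sided form of the energy-constrained continuity of entropy, cf.\ \cite{Wi16}.

\begin{lemma}\label{lem:cont}
If $\rho,\rho'$ are states and $\tr(\rho|\hat z|^2)\le h^{-m}$, then
\[
S(\rho)\le S(\rho')+C_m(1+L\|\rho-\rho'\|_{\tr}).
\]
In particular $S(\rho)\le C_mL$.
\end{lemma}
\begin{proof}
Let $a_i,a_i'$ be the eigenvalues in decreasing order, so that $\sum|a_i-a_i'|\le\|\rho-\rho'\|_{\tr}$. The $i$-th eigenvalue of $|\hat z|^2$ is at least $chi^{1/n}$, hence $\sum a_ii^{1/n}\le Ch^{-m-1}$. Write $a=\min(a,a')+bq$, where $q$ is a probability vector and $b\le\|\rho-\rho'\|_{\tr}$. The mixing inequalities for the Shannon entropy $H$ give $H(a)\le H(a')+bH(q)+\log2$. Comparing $q$ with the weights $ci^{-2}$ and using Jensen's inequality, we get
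\[
H(q)\le C+2n\log\sum q_ii^{1/n}\le C+2n\log(Ch^{-m-1}/b).\qedhere
\]
\end{proof}

\subsection{Random unitaries and time blocks}\label{sec:blocks}
For a piecewise continuous path $\gamma$ in $\R^{2n}$, let $\tilde U_\gamma(t)$ and $\tilde\varphi^t_\gamma$ be the quantum and classical evolutions of the Hamiltonian $p(t,z+\gamma(t))$. Set
\[
U_\gamma(t)=W_{\gamma(t)}\tilde U_\gamma(t),\qquad\varphi_\gamma^t=\gamma(t)+\tilde\varphi_\gamma^t.
\]
Let $\mathsf E=\R^{2n}$ in case (a) and $\mathsf E=\{0\}\times\R^n$ in case (b). Let $\gamma=\eps b$, with $b$ a standard Brownian motion in $\mathsf E$. By It\^o's formula,
\begin{equation}\label{eq:unravel}
\Phi_t\rho=\E\,U_\gamma(t)\rho U_\gamma(t)^*
\end{equation}
solves \eqref{eq:lindblad}, and this is the solution we mean throughout. The evolution between any two times is an average of unitary conjugations. It therefore contracts the trace norm, preserves bounds $\rho\le cI$, and does not decrease $S$. The Heisenberg equations and \eqref{eq:p} show that $\tr(\rho|\hat z|^2)$ grows at most exponentially in time. Thus Lemma~\ref{lem:cont} applies to all evolved states below, with $m$ depending only on $p$ and $\tau$.

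Fix $\beta$ and $\tau$, and then a small $\theta>0$. We divide time into $K$ blocks of integer length $T=\tau L/K+O(1)$ and put
\[
t=KT,\qquad t_k=kT,\qquad f=\varphi^T,\qquad M=h^{-\theta/10}.
\]
By monotonicity of $S$, it suffices to study such times $t$. Finitely many factors $Ce^{CT}L^C$, with $C$ depending only on $p$ and $n$, will occur. We fix $K$, independent of $h$, so large that they are all at most $M$ for small $h$. Inequalities between powers of $h$ are understood for $\theta$ small and then $h$ small.

A path on $[0,T]$ is \emph{tame} if $\sup|\gamma|\le\eps L$. We abbreviate $U_\gamma=U_\gamma(T)$, $\varphi_\gamma=\varphi^T_\gamma$, and $U=U_0$. Up to a phase, the unitary in \eqref{eq:unravel} is $U_{\gamma_K}\cdots U_{\gamma_1}$, where $\gamma_1,\dots,\gamma_K$ are the independent increments of the noise over the blocks. They are all tame with probability $1-o(1)$. For tame $\gamma$, Gronwall's inequality gives
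\begin{equation}\label{eq:flow}
|\varphi_\gamma-f|+\|d\varphi_\gamma-df\|\le M\eps,\qquad\|d(\varphi_\gamma^{\pm1})\|+\|d^2(\varphi_\gamma^{\pm1})\|\le M.
\end{equation}

\subsection{Wave packets}
For a symplectic matrix $F$, let $J(F)$ be the product of its $n$ largest singular values. The next lemma is a version of the Combescure--Robert expansion \cite{CR97}.

\begin{lemma}\label{lem:packet}
There is $R_0=h^{1/2-o(1)}$ such that, uniformly in $w,w'$ and in tame $\gamma$:
\begin{enumerate}
\item[(i)] $|\langle\psi_{w'},U_\gamma\psi_w\rangle|\le CJ(d\varphi_\gamma(w))^{-1/2}$.
\item[(ii)] The Husimi measure of $U_\gamma\psi_w$ has mass $O(h^\infty)$ outside $\varphi_\gamma(w+B_{R_0})+B_{R_0}$.
\item[(iii)] If $p$ is replaced by a fixed Hamiltonian which satisfies \eqref{eq:p} and equals $p$ within distance $1$ of $\{\varphi^u(w):0\le u\le T\}$, then $U_\gamma\psi_w$ changes by $O(h^\infty)$.
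\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_u=d\tilde\varphi^u_\gamma(w)$. From $\tilde U_\gamma(u)\psi_w$ remove the translation along the trajectory, the action phase and the metaplectic operator of $F_u$, and rescale to $h=1$. The resulting vector $g(u)$ starts from the standard Gaussian and evolves unitarily by $i\partial_ug=r_u^{\rm w}g$. Here $r_u(\zeta)$ is $h^{-1}$ times the cubic Taylor remainder of the Hamiltonian at the trajectory, evaluated at $h^{1/2}F_u\zeta$. By \eqref{eq:p},
\[
|\partial^\alpha r_u(\zeta)|\le C_\alpha h^{1/2}e^{CT}\langle\zeta\rangle^3,
\]
with $C$ independent of $\alpha$. The $j$-th term of the Dyson series for $g$ is thus $O(h^{j/4})$ in the Schwartz space. By unitarity, the remainder after $N$ terms is $O(h^{N/4})$ in $L^2$. The change of $p$ in (iii) alters $r_u$ only where $|\zeta|\ge h^{-1/4}$, so it alters each term by $O(h^\infty)$. This proves (iii).

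Write $F_T=O_1\operatorname{diag}(\sigma,\sigma^{-1})O_2$, with $O_1,O_2$ orthogonal and symplectic and $\sigma$ diagonal with entries at least $1$. The metaplectic operators of $O_1,O_2$ permute coherent states and act boundedly on the Schwartz space. The middle factor sends $g$ to $J(F_T)^{-1/2}g(\sigma^{-1}x)$. For $g$ in a bounded set of Schwartz functions, integration by parts bounds the overlap of this function with the coherent state at $(x_0,\xi_0)$ by
\[
C_NJ(F_T)^{-1/2}\langle\sigma^{-1}x_0\rangle^{-N}\langle\xi_0\rangle^{-N}.
\]
This proves (i). It also shows that for fixed $\delta>0$ and $\varrho=h^{1/2-\delta}$, the Husimi mass outside $\varphi_\gamma(w)+F_TB_\varrho+B_\varrho$ is $O(h^\infty)$. A diagonal argument lets $\delta\to0$ slowly with $h$. Since $M\varrho^2\le\varrho$, (ii) follows with $R_0=2\varrho$.
\end{proof}

Let $\chi_1,\dots,\chi_{k-1}$ be bounded by $1$ and supported in a fixed bounded set, let $k\le K$, and let the $\gamma_j$ be tame. Consider
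\[
u=U_{\gamma_k}\cT(\chi_{k-1})U_{\gamma_{k-1}}\cdots\cT(\chi_1)U_{\gamma_1}\psi_z.
\]
Call $(w_0,\dots,w_k)$ a \emph{chain} if $w_0=z$, $\chi_j(w_j)\ne0$ for $0<j<k$, and $w_j\in\varphi_{\gamma_j}(w_{j-1}+B_{R_0})+B_{R_0}$ for $0<j\le k$. Expand each $\cT(\chi_j)$ and apply Lemma~\ref{lem:packet}(ii) at the first step where the last condition fails. This gives
\begin{equation}\label{eq:chains}
\langle\psi_{w_k},u\rangle=\int_{\text{chains}}\prod_{j=1}^k\langle\psi_{w_j},U_{\gamma_j}\psi_{w_{j-1}}\rangle\prod_{j=1}^{k-1}\chi_j(w_j)\,d\mu(w_j)+O_{L^2(\mu)}(h^\infty).
\end{equation}
In particular, $m_u$ is carried by the endpoints of chains, up to mass $O(h^\infty)$.

A \emph{$\varrho$-pseudo-orbit} of maps $f_1,f_2,\dots$ is a sequence with $|w_j-f_j(w_{j-1})|\le\varrho$. By \eqref{eq:flow}, every chain is an $R$-pseudo-orbit of $f$, where
\[
R:=h^{-\theta}\max(\eps,h^{1/2}).
\]

\subsection{Commutators}
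Call $p$ \emph{reduced} if it is compactly supported in $z$ in case (a), or if $V$ is compactly supported in $x$ in case (b). We show in \S\ref{sec:trunc} that this can be assumed.

For linear $\ell$ and $\hat\ell=\Op(\ell)$ we have
\[
\tfrac ih[e^{i\hat\ell},A]=\int_0^1e^{is\hat\ell}\,(iH_\ell\cdot\nabla A)\,e^{i(1-s)\hat\ell}\,ds.
\]
Conjugation by $e^{is\hat\ell}$ is a translation of size $O(h|\ell|)$. Let $a$ be linear, or a $C_c^\infty$ function of $z$ or of $x$. Fourier decomposition then gives a linear map $\mathcal M_a$ on $2n$-tuples of operators with
\begin{equation}\label{eq:M}
\tfrac ih[\Op(a),A]=\mathcal M_a(\nabla A),\quad\|\mathcal M_aY\|\le C\|Y\|,\quad\|\mathcal M_aY-Y\cdot\Op(H_a)\|\le Ch\|\nabla Y\|.
\end{equation}
These bounds hold in operator norm and in trace norm. If $a$ depends only on $x$, then only $\nabla_\xi A$ enters. For reduced $p$, \eqref{eq:M} applies to $a=\partial_jp$.

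\begin{lemma}\label{lem:comm}
Let $p$ be reduced.
\begin{enumerate}
\item[(i)] For tame $\gamma$, the unitary $X_\gamma=U_\gamma U^{-1}$ satisfies $\|\nabla X_\gamma\|\le M\eps/h$.
\item[(ii)] If $A$, $\nabla A$ and $\nabla^2A$ are bounded then, viewing $\nabla A$ as a row vector,
\[
\|\nabla(U^{-1}AU)-U^{-1}(\nabla A)U\,\Op(df)\|\le Mh(\|\nabla A\|+\|\nabla^2A\|).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $X(u)=\tilde U_\gamma(u)AU_0(u)^{-1}$ and $P_\gamma=\Op(p(u,\cdot+\gamma(u)))$. For fixed $h$, $\nabla X(u)$ is bounded, as one sees by expanding the propagators in the bounded part of the Hamiltonian. We have
\[
\partial_u\nabla_jX=-\tfrac ih(P_\gamma\nabla_jX-\nabla_jX\,P)-\mathcal M_{\partial_jp}(\nabla X)-\tfrac ih(\nabla_jP_\gamma-\nabla_jP)X.
\]
The first term generates an isometric evolution, and $\|\nabla P_\gamma-\nabla P\|\le C|\gamma|$. Gronwall's inequality gives
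\begin{equation}\label{eq:gronwall}
\|\nabla X(u)\|\le Ce^{Cu}\big(\|\nabla A\|+h^{-1}\|A\|\sup|\gamma|\big).
\end{equation}
For $\gamma=0$ the same argument applies between any two times, in either direction. Taking $A=I$ and using $\|\nabla W_v\|\le C|v|/h$ proves (i).

\noindent 2. Let $\mathcal D=\partial_u+\frac ih[P,\cdot]$. Solve $\mathcal DA(u)=0$ and $\mathcal DY_0(u)=0$ with $A(T)=A$ and $Y_0(T)=\nabla A$. Then $\mathcal D\nabla_jA(u)=-\mathcal M_{\partial_jp}(\nabla A(u))$. Let $F_u$ be the Jacobian of the classical flow from time $u$ to time $T$. It satisfies $(\partial_u+H_p\cdot\partial_z)F_u=-F_u\,dH_p$, with $F_T=I$ and $F_0=df$. Put $Y=Y_0\Op(F_u)$. Since $\mathcal D$ is a derivation, the symbol calculus gives
\[
\mathcal DY_j=-Y\cdot\Op(H_{\partial_jp})+O(he^{CT}\|\nabla A\|).
\]
By \eqref{eq:gronwall} applied to $Y_0$, we have $\|\nabla Y\|\le Ce^{CT}(\|\nabla A\|+\|\nabla^2A\|)$. So by \eqref{eq:M}, $Y$ solves the equation of $\nabla A(u)$ up to an error $Che^{CT}(\|\nabla A\|+\|\nabla^2A\|)$. The two agree at $u=T$, and Gronwall's inequality proves (ii).
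\end{proof}

\section{Smoothing in trace norm}\label{sec:smoothing}

We now prove the quantum counterpart of the $L^1$ smoothing estimate of \cite{Li24}. As in that paper, the transport cannot be treated as a perturbation of the diffusion, since this would cost powers of $\eps^{-1}$. We instead apply Bismut's integration by parts \cite{Bi84} to the full evolution \eqref{eq:unravel}.

\begin{proposition}\label{prop:smooth}
Let $p$ be reduced. There is $C$, independent of $0<h,\eps\le1$, such that $\|\nabla\Phi_1\rho\|_{\tr}\le C/\eps$ for every state $\rho$. Consequently, for any random vector $v$,
\begin{equation}\label{eq:insert}
\|\E\,W_v(\Phi_T\rho)W_v^*-\Phi_T\rho\|_{\tr}\le C\eps^{-1}\E|v|.
\end{equation}
\end{proposition}
\begin{proof}
By convexity and density, assume that $\rho$ projects on a Schwartz function. Let $\rho(u)=\Phi_u\rho$, and let $N(u)$ be the trace norm of the components of $\nabla\rho(u)$ along $\mathsf E$. It is bounded on $[0,1]$ for fixed $h$.

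Take $s\le1$ and a smooth path $v(u)$ with $v(0)=0$. In case (a), put $g=v'$ and $a=v\cdot\partial_zp$. In case (b), take $v$ of the form $(y,y')$ and put $g=(0,y'')$ and $a=y\cdot\partial_xV$. In both cases $g(u)\in\mathsf E$. If $\mathcal L$ is the right-hand side of \eqref{eq:lindblad}, then
\[
(\partial_u-\mathcal L)(v\cdot\nabla\rho)=g\cdot\nabla\rho-\tfrac ih[\Op(a),\rho].
\]
Let $\Phi_{s,u}$ be the evolution from $u$ to $s$. Duhamel's formula gives
\[
v(s)\cdot\nabla\rho(s)=\int_0^s\Phi_{s,u}(g\cdot\nabla\rho(u))\,du-\frac ih\int_0^s\Phi_{s,u}[\Op(a),\rho(u)]\,du.
\]
Adding $\delta\int_0^ug$ to the noise $\gamma(u)$ adds $-\delta g\cdot\nabla$ to $\mathcal L$. The first integral is thus minus the derivative of \eqref{eq:unravel} in $\delta$ at $0$. By the Cameron--Martin formula it equals
\[
-\eps^{-1}\E\Big[\Big(\int_0^sg\cdot db\Big)U_\gamma(s)\rho U_\gamma(s)^*\Big],
\]
whose trace norm is at most $\eps^{-1}\|g\|_{L^2(0,s)}$. By \eqref{eq:M} and contraction, the second term has trace norm at most $C\sup|v|\int_0^sN$.

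For a unit vector $e$, choose $v=ue/s$ in case (a) and $y=u^2(u-s)e/s^2$ in case (b). Then $v(s)$ is an arbitrary unit vector of $\mathsf E$, and we obtain
\[
N(s)\le C\eps^{-1}s^{-1/2}+C\int_0^sN(u)\,du.
\]
Hence $N(s)\le C\eps^{-1}s^{-1/2}$. In case (b), the choice $s=1$, $y=u^2(3-2u)e$ then bounds $\nabla_x\rho(1)$. Finally, \eqref{eq:insert} follows from $\Phi_T=\Phi_1\Phi_{T-1}$.
\end{proof}

We will apply \eqref{eq:insert} to the following measurement. Fix a nonzero $\chi\in C_c^\infty(B_1;[0,1])$ and a scale $r\ge h^{1/2}$. Put $\chi_y=\chi((\cdot-y)/r)$ and $Q_y=c\cT(\chi_y)$. By \eqref{eq:schur}, we can choose $c>0$ so that $\int Q_y^2\,dy=I$.

\begin{lemma}\label{lem:Q}
We have $c\le Cr^{-n}$ and $\tr Q_y^2=(2\pi h)^{-n}$. Moreover,
\[
\int\|(\hat z-y)Q_yu\|^2dy\le Cr^2\|u\|^2,\qquad\int Q_y\rho Q_y\,dy=\E\,W_v\rho W_v^*,
\]
where $v$ is a random vector with $\E|v|^2\le C(h/r)^2$.
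\end{lemma}
\begin{proof}
The Weyl symbol $k$ of $Q_0$ is $c$ times the convolution of $\chi_0$ with a Gaussian of width $h^{1/2}\le r$. By \eqref{eq:schur}, the normalization means that $\|k\|_{L^2}=1$. This gives the first two claims, as well as $\|zk\|_{L^2}\le Cr$ and $\|\partial k\|_{L^2}\le C/r$. The third claim is \eqref{eq:schur} for $A=Q_0|\hat z|^2Q_0$.

For the last, write $Q_0=\int\kappa(v)W_v\,dv$, where $\kappa$ is a multiple of the symplectic Fourier transform of $k$ at $v/h$. Conjugation by $W_y$ multiplies $W_v$ by a phase linear in $y$. Plancherel's formula in $y$ gives the identity, with $v$ having density proportional to $|\kappa|^2$. Thus $\E|v|^2=h^2\|\partial k\|_{L^2}^2$.
\end{proof}

\section{Classical estimates for pseudo-orbits}

The number of blocks is fixed, so Lusin's theorem can take the place of Pesin charts. Discard an invariant null set from $\Omega$, and write the full Lyapunov spectrum as $\nu_1\ge\dots\ge\nu_{2n}$, so that $\nu_i=\lambda_i$ for $i\le n$. Put $\lambda_{n+1}=0$. Oseledets' theorem \cite{BP07} gives a measurable invariant splitting into subspaces on whose unit vectors $m^{-1}\log|d\varphi^mv|$ converges uniformly to the corresponding exponent. Let $G(y)$ be a measurable matrix whose columns are orthonormal bases of these subspaces, in decreasing order of exponent.

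Given $\eta>0$, the theorems of Lusin and Egorov give a compact set $\Gamma\subset\Omega$ with $|\Omega\setminus\Gamma|\le\eta$ on which the convergence is uniform and on which $G$, the exponents and their multiplicities are continuous. Distinct exponents are then uniformly separated on $\Gamma$. All $o(\cdot)$ terms below refer to $h\to0$ with $\theta,K,\Gamma$ fixed. Let $\Gamma'=\Gamma\cap f^{-1}(\Gamma)$, and let $\Gamma^+$ be the closed $h^\theta$-neighborhood of $\Gamma$. Since $f$ preserves $\Omega$ and volume, and $\Gamma$ is compact,
\begin{equation}\label{eq:Gamma}
|\Omega\setminus\Gamma'|\le2\eta,\qquad|\Gamma^+\setminus\Gamma'|\le\eta+o(1).
\end{equation}
For $y\in\Gamma'$, the matrix $\Delta(y)=G(f(y))^{-1}df(y)G(y)$ is block diagonal. The block of an exponent $\nu$ has all its singular values equal to $e^{\nu T+o(T)}$. By \eqref{eq:flow}, for tame $\gamma$ and $|w-y|\le h^{\theta/2}$,
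\begin{equation}\label{eq:near}
d\varphi_\gamma(w)=(I+o(1))df(y),\qquad J(d\varphi_\gamma(w))=e^{\Lambda(y)T+o(T)}.
\end{equation}
If $\lambda_1\le\bar\lambda$ on $\Omega$, we obtain in the same way
\begin{equation}\label{eq:lip}
\|d\varphi_\gamma(w)\|,\ \|d(\varphi_\gamma^{-1})(w')\|\le e^{\bar\lambda T+o(T)}\quad\text{for }|w-y|,\,|w'-f(y)|\le h^{\theta/2}.
\end{equation}

Call $(y_0,\dots,y_m)$, $m\le K$, \emph{good} if it is an $h^\theta$-pseudo-orbit of $f$ with $y_k\in\Gamma'$ for $k<m$ and $y_m\in\Gamma$. Along a good sequence the multiplicities are constant and the exponents vary by $o(1)$. We write $\lambda_i=\lambda_i(y_0)$. A sequence $w$ \emph{follows} $y$ if $|w_k-y_k|\le h^{\theta/2}$ for all $k$.

\begin{lemma}\label{lem:cone}
Let $w,w'$ be $\varrho$-pseudo-orbits of the same maps $\varphi_{\gamma_1},\dots,\varphi_{\gamma_m}$, with tame $\gamma_k$ (possibly zero). Suppose that both follow a good sequence $y$ and that $|w_0-w_0'|\le\varrho$. Put $c_k=G(y_k)^{-1}(w_k-w_k')$, and let $c^{\le j},c^{>j}$ denote the first $j$ and the remaining coordinates of $c$. Then
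\begin{align}
|c_m^{>j}|&\le|c_m^{\le j}|+\varrho e^{\lambda_{j+1}t_m+o(L)},&&0\le j\le n,\label{eq:cone}\\
|w_k-w_k'|&\le e^{o(L)}(\varrho+|w_m-w_m'|),&&0\le k\le m.\label{eq:rigid}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:near} and the continuity of $G$ on $\Gamma$,
\begin{equation}\label{eq:rec}
c_{k+1}=(I+o(1))u_k+O(\varrho),\qquad u_k:=\Delta(y_k)c_k.
\end{equation}
Suppose first that $j=0$ or $\nu_j>\nu_{j+1}$. Put $e_k=\max(\varrho,|c_k^{>j}|-|c_k^{\le j}|)$. Then
\[
|u_k^{>j}|\le e^{\nu_{j+1}T+o(T)}(|c_k^{\le j}|+e_k)\le o(1)|u_k^{\le j}|+e^{\lambda_{j+1}T+o(T)}e_k.
\]
With \eqref{eq:rec} this gives $e_{k+1}\le e^{\lambda_{j+1}T+o(T)}e_k$, and \eqref{eq:cone} follows. Any other $j$ is reduced to the largest smaller index of the kind just treated.

Now let $j$ be the number of positive exponents, so that $e_k\le\varrho e^{o(L)}$ for all $k$. By \eqref{eq:rec} and the last display,
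\[
|c_{k+1}^{\le j}|\ge\tfrac12|u_k^{\le j}|-\varrho e^{o(L)}\ge|c_k^{\le j}|-\varrho e^{o(L)}.
\]
Hence $|c_k|\le2|c_k^{\le j}|+e_k\le2|c_m|+\varrho e^{o(L)}$, which is \eqref{eq:rigid}.
\end{proof}

Inequality \eqref{eq:cone} says that the reachable points lie near a Lipschitz graph over the fast directions. This yields the two counts that we need.

\begin{lemma}\label{lem:count}
Let $R\le r\le h^\theta/M$ and tile $\R^{2n}$ by cubes of side $r$. For $z\in\Gamma'$, the number of sequences of $K$ cubes visited by $R$-pseudo-orbits $(z,w_1,\dots,w_K)$ of $f$ in $\Gamma'$ is at most
\[
\exp\Big(\sum_{i=1}^n\big(\lambda_it-\log(r/R)\big)_++C\theta L\Big).
\]
\end{lemma}
\begin{proof}
Fix the first $k$ cubes and a pseudo-orbit $(y_0,\dots,y_k)$ through them, and put $y_{k+1}=f(y_k)$. Any pseudo-orbit $(w_0,\dots,w_{k+1})$ through the same $k$ cubes follows this good sequence, and
\[
w_{k+1}\in y_{k+1}+df(y_k)B_{Cr}+B_{Cr}.
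\]
Let $j$ be the number of indices $i\le n$ with $Re^{\lambda_it_{k+1}}>r$. In the frame $G(y_{k+1})$, the first $j$ coordinates of $w_{k+1}$ lie in a box with sides $re^{\lambda_iT+o(T)}$, $i\le j$. By \eqref{eq:cone}, knowing them to within $r$ determines $w_{k+1}$ to within $re^{o(L)}$. So the next cube has at most $e^{(\lambda_1+\dots+\lambda_j)T+o(L)}$ possible values. Multiply over $k$ and use $\Lambda T\le C\theta L$.
\end{proof}

\begin{lemma}\label{lem:volume}
Consider a family of $\varrho$-pseudo-orbits, any two of which satisfy the hypotheses of Lemma~\ref{lem:cone} with the same $y$ and $m=K$. If their endpoints lie in a ball of radius $r\ge\varrho$, then these endpoints are contained in a set of volume at most
\[
e^{o(L)}\varrho^{2n}\prod_{i=1}^n\min(e^{\lambda_it},r/\varrho).
\]
\end{lemma}
\begin{proof}
Let $s_j=\min(\varrho e^{\lambda_jt},r)$, so that $s_{n+1}=\varrho$. By \eqref{eq:cone} with $j=0$, the set of endpoints has diameter at most $s_1e^{o(L)}$. A subset of diameter $s_je^{o(L)}$ splits into $(s_j/s_{j+1})^je^{o(L)}$ subsets of diameter $s_{j+1}e^{o(L)}$. This is trivial if $s_{j+1}=r$. Otherwise, cut the first $j$ coordinates into cubes of side $s_{j+1}$ and apply \eqref{eq:cone}. It remains to note that $\prod_j(s_j/s_{j+1})^j=\prod_i(s_i/\varrho)$.
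\end{proof}

\section{Entropy production}

We can now state the general result. For $0<\beta<1$, define
\[
s(\tau,z)=n(1-2\beta)_++\sum_{i=1}^n\big(\lambda_i(z)\tau-(\beta-\tfrac12)_+\big)_+.
\]

\begin{theorem}\label{thm:general}
Assume \eqref{eq:p} and either {\rm(a)} or {\rm(b)}, and let $\tau>0$. If $0<\beta<1$, then as $h\to0$,
\begin{gather}
\int_\Omega\Big(\frac{S_z(\tau L)}L-\min\{s(\tau,z),n\}\Big)_+dz\longrightarrow0,\label{eq:upper}\\
\int_{\{z\in\Omega:\ \tau<\tau_*(z)\}}\Big|\frac{S_z(\tau L)}L-s(\tau,z)\Big|\,dz\longrightarrow0.\label{eq:law}
\end{gather}
If $\beta>1$, then $S_z(\tau L)/L\to0$ in $L^1(\Omega)$.
\end{theorem}

The proof occupies \S\S\ref{sec:trunc}--\ref{sec:weak}. We send $h\to0$, then $\eta\to0$, then $\theta\to0$. Call a quantity $\delta(z)\ge0$ \emph{negligible} if $\limsup_{h\to0}\int_{\Gamma'}\delta\,dz$ tends to $0$ with $\eta$, for fixed $\theta$ and $K$. Sums, square roots and $K$-dependent multiples of negligible quantities are negligible. We have $S_z(t)\le CL$ and $|\Omega\setminus\Gamma'|\le2\eta$. It is therefore enough to bound $S_z(t)/L$ for $z\in\Gamma'$, up to $C\theta$ plus a negligible quantity, with $C$ independent of $\theta,K,\eta$.

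\subsection{Truncation}\label{sec:trunc}
\begin{lemma}\label{lem:trunc}
Let $\gamma_k,\gamma_k'$ be tame. Let $|a_k|\le1$ be independent of $z$, with $\|\cT(a_k)U_{\gamma_k'}-U_{\gamma_k}\|=o(1)$. Put $C_k=\cT(a_k1_{\Gamma'})U_{\gamma_k'}$. Then
\[
\|U_{\gamma_K}\cdots U_{\gamma_1}\psi_z-C_K\cdots C_1\psi_z\|
\]
is negligible, uniformly in the paths.
\end{lemma}
\begin{proof}
Let $u_k(z)=U_{\gamma'_k}C_{k-1}\cdots C_1\psi_z$. By telescoping and \eqref{eq:husimi}, the norm is at most $o(1)+\sum_km_{u_k}(\R^{2n}\setminus\Gamma')^{1/2}$. By \eqref{eq:chains} and $f(\Gamma')\subset\Gamma$, the measure $m_{u_k}$ has mass $O(h^\infty)$ outside $\Gamma^+$. The vector $u_k(z)$ is the image of $\psi_z$ under a contraction independent of $z$. So \eqref{eq:schur} gives $\int m_{u_k(z)}(E)\,dz\le|E|$ for every Borel set $E$. Take $E=\Gamma^+\setminus\Gamma'$ and use \eqref{eq:Gamma}.
\end{proof}

Multiply $p$ in case (a), or $V$ in case (b), by a cutoff equal to $1$ on a large ball. If the ball is large enough, the flow near the orbits of $\Omega$ is unchanged. Take $a_k=1$ and $\gamma_k'=\gamma_k$. By Lemma~\ref{lem:packet}(iii), the vectors $C_K\cdots C_1\psi_z$ for the two Hamiltonians differ by $O(h^\infty)$. By Lemma~\ref{lem:trunc}, the two states $\rho_z(t)$ are at negligible trace distance. By Lemma~\ref{lem:cont}, the two values of $S_z(t)/L$ differ negligibly. \emph{From now on $p$ is reduced.}

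\subsection{Upper bound}
Suppose that for all tame paths, the vector $C_K\cdots C_1\psi_z$ lies within $o(1)$ of a subspace of dimension $N$ which is independent of the paths. Then $\rho_z(t)$ is at negligible trace distance from a state of rank at most $N$. By Lemma~\ref{lem:cont}, $S_z(t)/L\le(\log N)/L$ up to a negligible error. We construct such subspaces in three ways.

\noindent 1. For a bounded Borel set $E$, the spectral subspace of $\cT(1_E)$ for $[1/L,1]$ has dimension at most $L\mu(E)$. Every vector $\cT(1_E)u$ with $\|u\|\le1$ is within $1/L$ of it. Take $a_k=1$ and $\gamma_k'=\gamma_k$. The choice $E=\Gamma'$ gives $\log N\le nL+o(L)$.

By \eqref{eq:chains}, we may also take for $E$ the intersection of $\Gamma'$ with the final cubes in Lemma~\ref{lem:count}, applied with $r=R$. This gives
\[
\log N\le n\log(R^2/h)+\Lambda t+C\theta L,
\]
which proves \eqref{eq:upper} for $\beta\le\frac12$.

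\noindent 2. Let $\frac12<\beta<1$ and $r=h^{1-\beta+\theta}$. The idea is that on a cube of side $r$ the noise only multiplies the state by a constant. By Lemma~\ref{lem:comm}(i), the function $w\mapsto\langle\psi_w,X_{\gamma_k}\psi_w\rangle$ is bounded by $1$ and has Lipschitz constant $O(M\eps/h)$. By \eqref{eq:berezin}, its anti-Wick quantization equals $X_{\gamma_k}+O(M\eps h^{-1/2})$. Let $a_k$ be the step function given by its values at the centers of the cubes of side $r$. Then
\[
\|\cT(a_k)-X_{\gamma_k}\|\le CM\eps(h^{-1/2}+r/h)=o(1).
\]
So Lemma~\ref{lem:trunc} applies with $\gamma_k'=0$. The vector $C_K\cdots C_1\psi_z$ is a combination, with coefficients bounded by $1$, of the vectors
\[
\cT(1_{c_K\cap\Gamma'})U\cdots\cT(1_{c_1\cap\Gamma'})U\psi_z,
\]
where $c_1,\dots,c_K$ are cubes. These vectors do not depend on the noise, and at most $h^{-2nK}$ of them are nonzero. By \eqref{eq:chains}, such a vector is $O(h^\infty)$ unless its cubes are among those counted in Lemma~\ref{lem:count}. Since $\log(r/R)=(\beta-\frac12-2\theta)L$, this completes the proof of \eqref{eq:upper}.

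\noindent 3. If $\beta>1$, the Lipschitz constant in Step 2 is $o(1)$. We can then take $a_k$ constant on all of $\Gamma'$, which gives $N=1$. This proves the last assertion of Theorem~\ref{thm:general}.

\subsection{Lower bound for $\beta<\frac12$}
For both lower bounds, fix $\bar\lambda>0$ with $\tau\bar\lambda<\beta+\min(\beta,\frac12)$. Replace $\Omega$ by its invariant subset $\{\lambda_1\le\bar\lambda\}$, and take $\theta$ small depending on $\bar\lambda$. These subsets exhaust $\{\tau<\tau_*\}$, so by \eqref{eq:upper} it suffices to show that $S_z(t)/L\ge s(\tau,z)-C\theta$ up to a negligible error.

\begin{lemma}\label{lem:typical}
Let $y_0=z,y_1,\dots,y_K$ be random, with $\int_{\Gamma'}\Prob(y_k\in E)\,dz\le|E|$ for all $k$ and all Borel sets $E$. Suppose that for each $k$ the event
\[
\{y_0,\dots,y_k\in\Gamma',\ |y_{k+1}-f(y_k)|>h^\theta\}
\]
has negligible probability. Then, except with negligible probability, $y$ is good and lies in $\Gamma'$.
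\end{lemma}
\begin{proof}
Outside the stated events, the first point not in $\Gamma'$ lies in $\Gamma^+\setminus\Gamma'$. Apply \eqref{eq:Gamma}.
\end{proof}

In both applications, the first hypothesis comes from the bound $\int_{\Gamma'}\Pi_z\,dz\le(2\pi h)^nI$, which is preserved by averages of unitary conjugations.

Now let $\beta<\frac12$ and $\sigma=\eps h^\theta$. Define a Markov chain by $y_0=z$ and the following rule. Given $y_{k-1}$ and $\gamma_k$, sample a point from the Husimi measure of $U_{\gamma_k}\psi_{y_{k-1}}$, and add an independent vector $v$ uniform in $B_\sigma$ to obtain $y_k$. By \eqref{eq:berezin},
\[
\E\,\Pi_{y_k}=\E\,W_{g+v}\,\Phi_T(\E\,\Pi_{y_{k-1}})\,W_{g+v}^*.
\]
By \eqref{eq:insert} and contraction, $\tilde\rho=\E\,\Pi_{y_K}$ satisfies $\|\tilde\rho-\rho_z(t)\|_{\tr}\le CKh^\theta$. By Lemma~\ref{lem:cont}, it suffices to bound $S(\tilde\rho)$ from below.

Let $\cG$ be the event that the $\gamma_k$ are tame and that $y$ is both good and a $2\sigma$-pseudo-orbit of the maps $\varphi_{\gamma_k}$. Since $2MR_0\le\sigma$, Lemmas~\ref{lem:packet}(ii) and~\ref{lem:typical} show that $1-\Prob(\cG)$ is negligible.

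Fix tame paths $\gamma_k$. The joint density of $(y_1,\dots,y_K)$ is at most $(C\sigma^{-2n})^K$. Let $y,y'$ be two sequences in $\cG$ with $y_K=y_K'$. Apply \eqref{eq:lip} inductively, forward from time $0$ and backward from time $t$. Since $\tau\bar\lambda<2\beta$, we get
\[
|y_k-y_k'|\le\sigma e^{\bar\lambda\min(t_k,t-t_k)+o(L)}\le h^\theta.
\]
Thus $y'$ follows $y$, and \eqref{eq:rigid} improves the bound to $|y_k-y'_k|\le\sigma e^{o(L)}$ for all $k$. It follows that $|d\varphi_{\gamma_{k+1}}(y_k)(y_k'-y_k)|\le\sigma e^{o(L)}$ as well. By \eqref{eq:near}, these two conditions confine $y_k'$, for $0<k<K$, to a set of volume $\sigma^{2n}e^{-\Lambda T+o(L)}$.

The law of $y_K$ on $\cG$ therefore has density at most $\sigma^{-2n}e^{-\Lambda(t-T)+o(L)}$. Hence
\[
\|\E\,1_{\cG}\Pi_{y_K}\|\le(h/\sigma^2)^ne^{-\Lambda(t-T)+o(L)}\le e^{-(s-C\theta)L}.
\]
By concavity of the entropy, $S(\tilde\rho)\ge\Prob(\cG)(s-C\theta)L-1$, as required.

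\subsection{Lower bound for $\frac12\le\beta<1$}\label{sec:weak}
Here measuring at scale $h^{1/2}$ may disturb the state too much. We measure instead at the coarser scale
\[
r=h^{1-\beta-\theta},\qquad R\le r\le h^{3\theta},
\]
and show that the whole record can be read from the final state.

Let $y_0=z$. Given the paths $\gamma_k$, let $(y_1,\dots,y_K)$ have density
\[
\|Q_{y_K}U_{\gamma_K}\cdots Q_{y_1}U_{\gamma_1}\psi_z\|^2.
\]
Let $u_k$ be the normalized state just after the $k$-th measurement, and let $\tilde\rho$ be the average of the projector on $u_K$. Since $h/r=\eps h^\theta$, Lemma~\ref{lem:Q} and \eqref{eq:insert} give $\|\tilde\rho-\rho_z(t)\|_{\tr}\le CKh^\theta$. Again it suffices to bound $S(\tilde\rho)$. Lemma~\ref{lem:Q} also gives
\begin{equation}\label{eq:moment}
\E\|(\hat z-y_k)u_k\|^2\le Cr^2.
\end{equation}

Let $\cG$ be the event that the $\gamma_k$ are tame, that $y$ is good and lies in $\Gamma'$, and that there is an $R$-pseudo-orbit $w$ of $f$ with $w_0=z$ and $|w_k-y_k|\le r$. We claim that $1-\Prob(\cG)$ is negligible. Indeed, take tame paths. By \eqref{eq:chains} and \eqref{eq:husimi}, the probability is $O(h^\infty)$ that $y_1,\dots,y_k\in\Gamma'$ and yet no chain stays within $r$ of $y_1,\dots,y_{k+1}$. If such a chain exists, then $|y_{k+1}-f(y_k)|\le r+R+Mr\le h^\theta$. So Lemma~\ref{lem:typical} applies, its first hypothesis following from $\tr Q_y^2=(2\pi h)^{-n}$.

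Take nested tilings by cubes of side $r$ and of side between $h^\theta$ and $2h^\theta$. If $y_k\in\Gamma$, let $Y_k$ and $\bar Y_k$ be the small and the large cube containing it. Otherwise give both an extra value $*$. For $k=K$, redefine $\bar Y_K=Y_K$. Thus $\bar Y$ is a function of $Y$, which takes at most $h^{-2nK}$ values.

Let $\mathsf q$ denote the quantum system at the final time, and consider the classical--quantum state of $(Y,\mathsf q)$. The mutual information of $Y$ and $\mathsf q$ is at most $S(\tilde\rho)$. The chain rule and strong subadditivity (see \cite{Ho19}) give
\begin{equation}\label{eq:info}
S(\tilde\rho)\ge H(Y)-H(Y|\mathsf q)\ge H(Y)-H(Y|\bar Y)-\sum_{k=1}^KH(\bar Y_k|\mathsf q).
\end{equation}
A conditional entropy can only increase when $\mathsf q$ is replaced by the outcome of a measurement on it. We also use Fano's inequality in the following form. Suppose that, except with negligible probability, one of our variables lies in a list of $e^{o(L)}$ values determined by the conditioning variable. Then its conditional entropy divided by $L$ is negligible. We now estimate the terms of \eqref{eq:info}.

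\noindent 1. \emph{The entropy of the record.} Fix a value of $Y$ attained on $\cG$, say by the good sequence $y^*$. Fix tame paths and outcomes $y_k$ in these cubes, and apply \eqref{eq:chains} to
\[
u=U_{\gamma_K}\cT(\chi_{y_{K-1}})\cdots\cT(\chi_{y_1})U_{\gamma_1}\psi_z.
\]
Consider chains with $|w_K-y_K|\le r$. Moving each $w_k$, $k<K$, by at most $R_0$ turns such a chain into a $2R_0$-pseudo-orbit of the maps $\varphi_{\gamma_k}$ which follows $y^*$.

By \eqref{eq:rigid}, chains with a given endpoint are within $h^{1/2-o(1)}$ of each other. They therefore fill a set of $\mu^{\otimes(K-1)}$-measure at most $e^{o(L)}$. By Lemma~\ref{lem:packet}(i) and \eqref{eq:near}, the integral in \eqref{eq:chains} is at most $e^{-\Lambda t/2+o(L)}$. By Lemma~\ref{lem:volume}, the endpoints lie in a set of $\mu$-measure at most $e^{o(L)}\prod_i\min(e^{\lambda_it},rh^{-1/2})$. So \eqref{eq:husimi} yields
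\[
\|\cT(\chi_{y_K})u\|^2\le\exp\Big(-\sum_{i=1}^n\big(\lambda_it-\log(rh^{-1/2})\big)_++o(L)\Big)\le e^{-(s-C\theta)L}.
\]
The normalization of the $Q_y$ and integration over the cubes contribute $(c^2r^{2n})^K=O(1)$. Each value of $Y$ thus has probability at most $e^{-(s-C\theta)L}$ on $\cG$, and
\[
H(Y)\ge\Prob(\cG)(s-C\theta)L-1.
\]

\noindent 2. \emph{The fine record from the coarse one.} Take two outcomes $y,y'$ in $\cG$ with the same $\bar Y$. Their pseudo-orbits $w,w'$ both follow $y$, start at $z$, and end within $Cr$ of each other. By \eqref{eq:rigid}, $|y_k-y_k'|\le re^{o(L)}$ for all $k$. Hence $H(Y|\bar Y)/L$ is negligible.

\noindent 3. \emph{The last time and the early times.} Measure $\mathsf q$ in coherent states, so that the outcome has law $m_{u_K}$. By \eqref{eq:moment} and \eqref{eq:husimi}, it is within $Lr$ of $y_K$ with probability $1-o(1)$. So $H(\bar Y_K|\mathsf q)/L$ is negligible.

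Next let $k<K$ and $\bar\lambda t_k\le(\frac12-3\theta)L$. By induction with \eqref{eq:lip}, the pseudo-orbits of any two outcomes in $\cG$ satisfy
\[
|w_k-w_k'|\le Re^{\bar\lambda t_k+o(L)}\le h^\theta.
\]
So $\bar Y_k$ takes $O(1)$ values on $\cG$, and $H(\bar Y_k|\mathsf q)/L$ is negligible.

\noindent 4. \emph{The late times.} Since $\tau\bar\lambda<\beta+\frac12$, each remaining $k<K$ satisfies
\begin{equation}\label{eq:late}
\bar\lambda(t-t_k)\le(\beta-4\theta)L.
\end{equation}
To read $\bar Y_k$, we apply $U^{-(K-k)}$ to $\mathsf q$ and measure in coherent states. We will show that the outcome is within $h^\theta$ of $y_k$, except with negligible probability.

The outcomes after the $k$-th play no role here. By Lemma~\ref{lem:Q}, we may replace the later measurements by independent random translations of size $O(\eps h^\theta)$ in mean square. We absorb these as jumps at the ends of the paths $\gamma_j$, $j>k$, which remain tame with probability $1-o(1)$. We work on this event. Put $u_k'=u_k$ and $u_j'=U_{\gamma_j}u_{j-1}'$ for $j>k$. The state we measure is $V_ku_k$, where
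\[
V_K=I,\qquad V_j=U^{-1}V_{j+1}X_{\gamma_{j+1}}U.
\]

We approximate $V_j$ by an operator which almost commutes with $\hat z$. Choose $0\le\vartheta\le1$ equal to $1$ within $h^\theta$ of $\Gamma'$ and to $0$ beyond $2h^\theta$, with $|\partial^\alpha\vartheta|\le C_\alpha h^{-\theta|\alpha|}$. Let $\Theta=\cT(\vartheta)$. By \eqref{eq:lip} and the symbol calculus,
\[
\|\Op(df)\Theta\|\le e^{\bar\lambda T+o(T)},\qquad\|\nabla\Theta\|\le Ch^{-\theta}.
\]
The projectors on $u_j'$ and on $u_j$ have the same average. Since $y_j\in\Gamma'$ except with negligible probability, \eqref{eq:moment} and \eqref{eq:husimi} show that $\E\|(I-\Theta)u_j'\|^2$ is negligible.

Let $A^\natural$ be the average of $W_vAW_v^*$ against a smooth compactly supported probability density at scale $h^{1-2\theta}$. This operation does not increase $\|A\|$ or $\|\nabla A\|$, and
\[
\|\nabla^2A^\natural\|\le Ch^{2\theta-1}\|\nabla A\|,\qquad\|A-A^\natural\|\le Ch^{1-2\theta}\|\nabla A\|.
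\]
Define contractions by
\[
\tilde V_K=I,\qquad A_j=\tilde V_{j+1}X_{\gamma_{j+1}},\qquad\tilde V_j=U^{-1}A_j^\natural U\Theta,
\]
and let $n_j=h\|\nabla\tilde V_j\|$. Both parts of Lemma~\ref{lem:comm} give
\[
n_j\le\big(e^{\bar\lambda T+o(T)}+CMh^{2\theta}\big)(n_{j+1}+M\eps)+Ch^{1-\theta}.
\]
We have $Mh^{2\theta}\le1$ and $h^{1-\theta}\le\eps$. So \eqref{eq:late} yields, for all $j\ge k$,
\[
n_j\le M\eps\,e^{\bar\lambda(t-t_j)+o(L)}\le h^{3\theta},\qquad\|A_j-A_j^\natural\|\le Ch^\theta.
\]
Since $u_{j+1}'=X_{\gamma_{j+1}}Uu_j'$,
\[
\|(V_j-\tilde V_j)u_j'\|\le\|(V_{j+1}-\tilde V_{j+1})u_{j+1}'\|+\|A_j-A_j^\natural\|+\|(I-\Theta)u_j'\|.
\]
Thus $\|(V_k-\tilde V_k)u_k\|$ has negligible expectation. On the other hand,
\[
\|(\hat z-y_k)\tilde V_ku_k\|\le Cn_k+\|(\hat z-y_k)u_k\|,
\]
which is $O(h^{3\theta})$ in mean square by \eqref{eq:moment}. By \eqref{eq:husimi} and Chebyshev's inequality, the expected Husimi mass of $\tilde V_ku_k$ outside $y_k+B_{h^\theta}$ is $o(1)$. The corresponding mass for $V_ku_k$ is therefore negligible. The outcome leaves $O(1)$ choices for $\bar Y_k$, and so $H(\bar Y_k|\mathsf q)/L$ is negligible.

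Inserting Steps 1--4 in \eqref{eq:info} gives $S(\tilde\rho)/L\ge s-C\theta$ up to a negligible error. This proves \eqref{eq:law} and completes the proof of Theorem~\ref{thm:general}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:ZP}]
On the set in (i) we have $s(\tau_2,z)-s(\tau_1,z)=(\tau_2-\tau_1)\Lambda(z)$, so (i) follows from \eqref{eq:law}. Part (iii) is contained in Theorem~\ref{thm:general}. For (ii), note that when $n=1$ and $\lambda_1(z)>0$, the function $s(\cdot,z)$ reaches $1$ exactly at $\tau_*(z)$. Where $\tau<\tau_*(z)$ we use \eqref{eq:law}. Elsewhere the upper bound is \eqref{eq:upper}. The lower bound follows from the monotonicity of $S_z$ and from \eqref{eq:law} at rational times $\tau'<\tau_*(z)$.
\end{proof}

\subsection{An example}\label{sec:example}
Let $n=2$ and $p=p_1(t,x_1,\xi_1)+p_2(t,x_2,\xi_2)$, with $\Omega=\Omega_1\times\Omega_2$. The state $\rho_z(t)$ is a tensor product, so its entropy is a sum. Let $s_1,s_2$ be the functions $s$ of the two factors. By Theorem~\ref{thm:ZP}(ii), for all $\tau>0$,
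\[
S_z(\tau L)/L\longrightarrow\min(s_1,1)+\min(s_2,1).
\]
Suppose that the first factor has the strictly larger exponent, for instance that $p_1$ is Katok's example and $p_2=0$ in case (a). Then $s_1$ reaches $1$ at $\tau_*$, while $s_2$ is still less than $1$. Just after $\tau_*$ the limit is strictly smaller than $\min(s_1+s_2,2)$. So the restriction $\tau<\tau_*$ in \eqref{eq:law} cannot be relaxed to any longer time interval without further assumptions on the dynamics, even if $s$ is replaced by $\min(s,n)$.

\end{document}
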